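\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\let\le\leqslant
\let\ge\geqslant
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Span}{Span}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bf Definition}
\numberwithin{equation}{section}

\begin{document}
\title{A note on the linear independence of $p$-adic $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$ and every Dirichlet character $\chi$, we show that the Kubota--Leopoldt values $L_p(k,\chi\omega^{1-k})$ with $2\le k\le s$ span a space of dimension $\gg(s/\log s)^{2/3}$. The previous bound was logarithmic in $s$. The same argument shows that the $p$-adic Hurwitz zeta values of weight at most $s$ at the fractions with denominator $Q$ span a space of dimension at least $(Qs)^{2/3-o(1)}$, and it gives a power of $Q$ already for a single weight. It also shows that, uniformly in $p$, the dimension of the span of $\zeta_p(3),\dots,\zeta_p(s)$ is $\gg s/p$ for $p\le s\le p^2$.
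\end{abstract}

\section{Introduction}

Since Ap\'ery's theorem on $\zeta(3)$ \cite{Ape1979}, the arithmetic of zeta values has been studied in two ways: one number at a time, or by showing that a long list of values spans a large vector space. On the $p$-adic side, the first approach has reached only a few cases. Calegari \cite{Cal2005} proved the irrationality of $\zeta_2(3)$ and $\zeta_3(3)$; see also Beukers \cite{Beu2008}. Calegari, Dimitrov and Tang \cite{CDT2025} treated $\zeta_2(5)$, for which Lai, Sprang and Zudilin \cite{LSZ2025} later found explicit rational approximations. A proof for $\zeta_2(7)$ has been posted by Kilani \cite{Kil2026}.

The second approach goes back to Ball and Rivoal \cite{BR2001}. Their bound $\gg\log s$ for the dimension of the span of $\zeta(3),\zeta(5),\dots,\zeta(s)$ was raised to $\gg\sqrt{s/\log s}$ by Fischler \cite{Fis2026}. For $p$-adic $L$-values and $p$-adic Hurwitz zeta values, the published dimension bounds are still of order $\log s$; they are due to Sprang \cite{Spr2020}, with a better constant obtained by Lai \cite{Lai2024}. Lai and Sprang \cite{LS2023} showed that $\gg_p\sqrt{s/\log s}$ of the values $\zeta_p(k)$ with $k\le s$ are irrational, but this says nothing about their linear independence. Kawashima and Po\"els \cite{KP2026} obtain full linear independence of Hurwitz values at points whose $p$-adic size is very large in terms of the weight.

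In this note we prove a power bound for all Kubota--Leopoldt $L$-functions, with an exponent larger than the one in Fischler's complex theorem. We write $\omega$ for the Teichm\"uller character and
\[
Z(k,x)=\frac1{k-1}\int_{\Z_p}\frac{\d t}{(x+t)^{k-1}}\qquad(k\ge2,\ |x|_p>1)
\]
for the $p$-adic Hurwitz zeta value; see Section~\ref{sec:volk} for the normalisation. Number fields are regarded as subfields of $\C_p$.

\begin{theorem}\label{thm:L}
Let $p$ be a prime, $\chi$ a Dirichlet character and $K$ a number field containing the values of $\chi$. There is $c>0$ such that, for all $s\ge2$,
\[
\dim_K\Span_K\bigl\{1,\ L_p(k,\chi\omega^{1-k}):2\le k\le s\bigr\}\ge c\Bigl(\frac s{\log s}\Bigr)^{2/3}.
\]
The same holds for the values $Z(k,x)$, for any fixed rational $x$ with $|x|_p>1$ and any fixed number field $K$.
\end{theorem}

The weight and the denominator play the same role in the proof, so they can be allowed to grow together.

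\begin{theorem}\label{thm:hybrid}
Fix a prime $p$ and an integer $w\ge2$. There is $c>0$ with the following property. For every positive multiple $Q$ of $p$ and every integer $s\ge w$, put $X=Q(s-w+1)$. Then
\[
\dim_\Q\Span_\Q\bigl\{1,\ Z(k,a/Q):w\le k\le s,\ 0<a<Q,\ p\nmid a\bigr\}
\ge c\Bigl(\frac{\varphi(Q)}Q\Bigr)^{1/3}\Bigl(\frac X{\log X}\Bigr)^{2/3}.
\]
\end{theorem}

For $s=w$ this is a lower bound $Q^{2/3-o(1)}$ in the $p$-adic analogue of the Chowla--Milnor problem, which concerns the Hurwitz values of one fixed weight; see \cite{CM2026} for recent work on the complex problem.

Our last result makes the dependence on $p$ explicit for $\zeta_p(k)=L_p(k,\omega^{1-k})$. Lai, Lupu and Sprang \cite{LLS2025} found one irrational value with $k\le p+p/\log p+5$ for every $p\ge5$. We show that new linearly independent values keep appearing at this rate up to $k=p^2$.

\begin{theorem}\label{thm:unif}
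There is an absolute constant $c>0$ such that, for every prime $p$ and every integer $s\ge p$,
\[
\dim_\Q\Span_\Q\{1,\ \zeta_p(k):2\le k\le s\}\ge
\begin{cases}
c\,s/p&\text{if } s\le p^2,\\[2pt]
c\,p^{-1/3}\bigl(s\log p/\log s\bigr)^{2/3}&\text{if } s\ge p^2.
\end{cases}
\]
\end{theorem}

All three theorems follow from one inequality, Proposition~\ref{prop:main}, and its proof uses a single determinant. The entries are Taylor coefficients of polynomial multiples of Hurwitz zeta functions, taken at many rational points. If the span of the zeta values has small dimension, there are enough such functions to prescribe these coefficients to be arbitrary elements of $K$. This produces a non-zero algebraic integer that is too small $p$-adically.

Several of the ingredients are borrowed. Determinants entered the recent work on zeta values through Fauzan's proof of the irrationality of $\zeta(5)$ \cite{Fau2026}. Fischler, Lai, Sprang and Zudilin \cite{FLSZ2026} used them to count irrational odd zeta values, and suggested that dimension bounds might also be within reach. Our determinant is not of Hankel type; it is estimated like Laurent's interpolation determinants \cite{Lau1991}. Dilating the lattice of summation is the device behind the elimination method of Zudilin and Sprang \cite{Zud2018,FSZ2019}. Here we use dilations to enlarge the supply of auxiliary functions, and no particular weight is eliminated. The idea of lowering the cost of denominators from the weight to its logarithm is taken from Fischler \cite{Fis2026}. The non-vanishing argument is a difference analogue of Shidlovsky's lemma.

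\section{Preliminaries}

\subsection{Volkenborn integrals and $p$-adic $L$-values}\label{sec:volk}

We refer to \cite[Chap.~11]{Coh2007} for the facts in this subsection. The Volkenborn integral is
\[
\int_{\Z_p}f(t)\,\d t=\lim_{n\to\infty}p^{-n}\sum_{0\le t<p^n}f(t).
\]
It sends $t^j$ to the Bernoulli number $B_j$, and $|B_j|_p\le p$. Hence, for $x\in\C_p$ with $|x|_p>1$,
\begin{equation}\label{eq:Z}
Z(k,x)=\frac1{k-1}\sum_{j\ge0}\binom{1-k}jB_j\,x^{1-k-j}.
\end{equation}
These analytic functions satisfy
\begin{equation}\label{eq:Zprop}
Z(k,x+1)=Z(k,x)-x^{-k},\qquad \frac{\partial}{\partial x}Z(k,x)=-k\,Z(k+1,x).
\end{equation}
Put $q_p=p$ for odd $p$, and $q_2=4$. For $x\in\Q_p$ with $|x|_p\ge q_p$ one has $Z(k,x)=\omega(x)^{1-k}\zeta_p(k,x)$, where $\zeta_p(k,x)$ is the usual $p$-adic Hurwitz zeta function. If $Q$ is a common multiple of $q_p$ and the conductor of $\chi$, then
\begin{equation}\label{eq:L}
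L_p(k,\chi\omega^{1-k})=Q^{-k}\sum_{\substack{0<a<Q\\ p\nmid a}}\chi(a)\,Z(k,a/Q).
\end{equation}
In particular, $\zeta_p(k)$ is normalised as in \cite{LSZ2025}.

\subsection{Binomial polynomials}

Let $d_n$ be the least common multiple of $1,\dots,n$, so that $\log d_n=n+o(n)$. Let $D_{T,H}$ be the least common multiple of all products of at most $H$ distinct positive integers not exceeding $T$. The next lemma is a variant of a denominator estimate in \cite{Fis2026}.

\begin{lemma}\label{lem:den}
Let $E,H,T$ be positive integers. Let $U(y)$ be a product of polynomials $\binom{y+\beta}l$ with $\beta\in E^{-1}\Z$, and assume that $\deg U\le T$. Then
\[
E^{2T}D_{T,H}\cdot\frac{U^{(i)}(y_0)}{i!}\in\Z\qquad\text{for } y_0\in E^{-1}\Z \text{ and } 0\le i\le H.
\]
For fixed $H$ we have $\log D_{T,H}\le(1+\log H)T+o(T)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
For $\xi\in E^{-1}\Z$, the number $\binom\xi l$ is integral at the primes not dividing $E$. At a prime $\ell\mid E$ its valuation is at least $-l\,v_\ell(E)-v_\ell(l!)\ge-2l\,v_\ell(E)$. Thus $E^{2T}U(y_0+Y)$ is an integer-valued polynomial in $Y$, and so it is a $\Z$-linear combination of the $\binom Ya$ with $a\le T$. For $a\ge1$,
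\[
\binom Ya=\frac Ya\prod_{j=1}^{a-1}\Bigl(\frac Yj-1\Bigr).
\]
The coefficient of $Y^i$ here is a signed sum of reciprocals of products of $i$ distinct positive integers $\le a$. This proves the first assertion.

The primes $\ell\le\sqrt T$ contribute $O(\sqrt T\log T)$ to $\log D_{T,H}$. For $\ell>\sqrt T$ we have $v_\ell(D_{T,H})\le\min\{H,\lfloor T/\ell\rfloor\}$. By the prime number theorem these primes contribute at most
\[
\sum_{j=1}^H\ \sum_{\ell\le T/j}\log\ell=T\sum_{j=1}^H\frac1j+o(T).\qedhere
\]
\end{proof}

We also need the identity
\begin{equation}\label{eq:split}
\frac1{\xi-v}\binom{\xi-1}L=\frac1{v\binom Lv}\binom{\xi-1}{v-1}\binom{\xi-v-1}{L-v}\qquad(1\le v\le L).
\end{equation}
The integer $v\binom Lv$ divides $d_L$, because its reciprocal equals $\int_0^1t^{v-1}(1-t)^{L-v}\,\d t$. Finally, for complex $\xi$,
\begin{equation}\label{eq:binsize}
\Bigl|\binom\xi l\Bigr|\le2^{|\xi|+l}.
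\end{equation}

\subsection{Modules of polynomial vectors}

The degree of a vector in $K[x]^M$ is the largest degree of its coordinates. For a submodule $\cN\subset K[x]^M$, we write $\cN_{<T}$ for the $K$-space of its elements of degree less than $T$.

\begin{lemma}\label{lem:reduced}
Let $\cN\subset\cN'\subset K[x]^M$ be submodules. Assume that $\cN_{<T}$ and $\cN'$ have the same $K(x)$-span. Then
\[
\dim_K\cN'_{<T}\ge\dim_K\cN_{<T}+\dim_K(\cN'/\cN).
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the common rank. The module $\cN$ has a reduced basis $v_1,\dots,v_\rho$, that is, one whose leading coefficient vectors are linearly independent (see \cite{For1975}; any basis with minimal sum of degrees will do). Put $e_i=\deg v_i$. Then $\deg\sum P_iv_i=\max_i(\deg P_i+e_i)$, and $\sum e_i$ is the largest degree of a $\rho\times\rho$ minor of the basis. Since $\cN_{<T}$ spans a space of dimension $\rho$ over $K(x)$, every $e_i$ is less than $T$. Hence $\dim\cN_{<T}=\rho T-\sum e_i$.

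For a reduced basis of $\cN'$, with degrees $e_i'$, we get $\dim\cN'_{<T}\ge\rho T-\sum e_i'$. The minors of the two bases differ by the determinant of the transition matrix, whose degree is $\dim(\cN'/\cN)$. Therefore $\sum e_i-\sum e_i'=\dim(\cN'/\cN)$.
\end{proof}

\section{Auxiliary functions and linear forms}\label{sec:aux}

We fix the following data:
\begin{itemize}
\item a number field $K$ of degree $\kappa$, and integers $w\ge2$ and $h\ge1$;
\item positive integers $q$ and $E$ with $pq\mid E$;
\item a set $\cA\subset E^{-1}\Z\cap(0,1)$ of cardinality $A\ge1$, whose elements are pairwise incongruent modulo $q^{-1}\Z$ and satisfy $|q\alpha|_p>1$;
\item non-zero coefficients $c_\alpha\in K$ for $\alpha\in\cA$.
\end{itemize}
The functions
\[
\Phi_k(y)=\sum_{\alpha\in\cA}c_\alpha Z(k,y+\alpha)
\]
are analytic on the disc $|qy|_p<p$, which contains $q^{-1}\Z$. Define
\[
W=\Span_K\bigl\{1,\ \Phi_k(j/q):0\le j<q,\ w\le k\le w+2h-2\bigr\},\qquad\delta=\dim_KW.
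\]
For an integer $b\ge1$, let $\Lambda_b$ be the set of integers $\lambda$ with $1\le\lambda\le b$ and $\gcd(\lambda,E)=1$.

\begin{proposition}\label{prop:main}
Put $\tau=\log(2hE^2)+4$. For every integer $b\ge1$,
\[
\delta\ge\min\Bigl\{Awb\,|\Lambda_b|,\ \frac{qh\log p}{8\kappa Awb\,\tau}\Bigr\}.
\]
\end{proposition}

The proof is completed in Section~\ref{sec:proof}. Throughout it, $b$ is fixed and we assume that
\begin{equation}\label{eq:hyp}
\delta<Awb\,|\Lambda_b|.
\end{equation}
The only parameter that tends to infinity is an integer $n$, and implied constants may depend on everything else. We put
\[
T=2Awbn,\qquad N=qhn,\qquad M=qh|\Lambda_b|+1.
\]

For $\lambda\in\Lambda_b$ and $0\le j<q$, let
\[
g_{\lambda,j}(x)=\Phi_w(y),\qquad\text{where } y=\lambda x+j/q.
\]
Below, $y$ always has this meaning for the pair $(\lambda,j)$ under consideration. By \eqref{eq:Zprop}, for any integer $i\ge0$,
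\begin{equation}\label{eq:shift}
g_{\lambda,j}(x+i)=g_{\lambda,j}(x)-\sum_{\alpha\in\cA}c_\alpha\sum_{u=0}^{\lambda i-1}(y+\alpha+u)^{-w}.
\end{equation}

Let $\cE$ be the $M$-dimensional $K(x)$-vector space with basis the symbols $1$ and $g_{\lambda,j}^{(r)}$, where $0\le r<h$. Formula \eqref{eq:shift} with $i=1$, together with its derivatives, defines a semilinear shift operator $\sigma$ on $\cE$. Every element of $\cE$ determines a meromorphic function on the disc $|qx|_p<p$, and $\sigma$ corresponds to $x\mapsto x+1$. Ranks, dimensions and degrees always refer to the symbols.

\begin{definition}\label{def:M}
Let $\cM_n\subset\cE$ be the set of elements
\begin{equation}\label{eq:F}
F=P_0+\sum_{\lambda,j}\sum_{r=0}^{h-1}\frac1{r!}\bigl(P_{\lambda,j,r}\,g_{\lambda,j}\bigr)^{(r)},
\end{equation}
expanded by the Leibniz rule, where $P_0,P_{\lambda,j,r}\in K[x]$ and each $P_{\lambda,j,r}$ is divisible by
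\[
\Pi_{\lambda,n}(y)=\prod_{\alpha\in\cA}\binom{y+\alpha-1}{\lambda n}^{w}.
\]
\end{definition}

The identity $x\,G^{(r)}=(xG)^{(r)}-rG^{(r-1)}$ shows that $\cM_n$ is a $K[x]$-submodule of $K[x]^M$. The Leibniz rule is triangular and differentiation lowers degrees. So the representation \eqref{eq:F} is unique, and $\deg F$ is the largest degree of the polynomials occurring in it. Consequently $(\cM_n)_{<T}$ has the $K$-basis $\mathcal B$ consisting of
\begin{equation}\label{eq:basis}
\binom xl\quad(0\le l<T),\qquad
\frac1{r!}\frac{\d^r}{\d x^r}\Bigl(\Pi_{\lambda,n}(y)\binom yl\Phi_w(y)\Bigr)\quad(0\le l<T-Aw\lambda n).
\end{equation}

Our linear forms are the Taylor coefficients
\[
J_{m,i}(F)=\frac1{i!}F^{(i)}\Bigl(\frac mq\Bigr)\qquad(m\ge0,\ 0\le i<h).
\]

\begin{lemma}\label{lem:forms}
If $F\in\cE$ has polynomial coordinates, then $J_{m,i}(F)\in W$.
\end{lemma}

\begin{proof}
At $x=m/q$ the variable $y$ takes a value $y_0=j'/q+\nu$, with integers $0\le j'<q$ and $\nu\ge0$. By \eqref{eq:Zprop},
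\begin{equation}\label{eq:local}
\Phi_w(y_0+\eta)=\sum_{e\ge0}\binom{-w}e\Phi_{w+e}(j'/q)\,\eta^e-\sum_{\alpha\in\cA}c_\alpha\sum_{v=1}^{\nu}(y_0+\eta+\alpha-v)^{-w}.
\end{equation}
Only the Taylor coefficients of order at most $2h-2$ enter $J_{m,i}(F)$, and these lie in $W$.
\end{proof}

We write $J(F)\in W^N$ for the vector of the $J_{m,i}(F)$ with $0\le m<qn$ and $0\le i<h$. Fix a $K$-basis $\theta_1=1,\theta_2,\dots,\theta_\delta$ of $W$, and decompose
\begin{equation}\label{eq:decomp}
J=\theta_1J_1+\dots+\theta_\delta J_\delta,
\end{equation}
with $K$-linear maps $J_e\colon\cM_n\to K^N$.

\section{Non-vanishing}

The coprimality condition in the definition of $\Lambda_b$ guarantees that the dilated functions are independent, in the following sense.

\begin{lemma}\label{lem:socle}
Every non-zero $\sigma$-stable subspace of $\cE$ contains $1$.
\end{lemma}

\begin{proof}
Choose a non-zero element
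\[
F=R+\sum C_{\lambda,j,r}\,g_{\lambda,j}^{(r)}
\]
of the subspace with as few non-zero coefficients $C_{\lambda,j,r}$ as possible. If there are none, we are done. Otherwise we scale $F$ so that one of them equals $1$. Then $\sigma F-F$ has fewer non-zero coefficients, so it vanishes. Hence all the $C_{\lambda,j,r}$ are constants, and by \eqref{eq:shift}
\begin{equation}\label{eq:summable}
R(x+1)-R(x)=\sum_{\lambda,j,r}C_{\lambda,j,r}\,\frac{\d^r}{\d x^r}\sum_{\alpha\in\cA}c_\alpha\sum_{u=0}^{\lambda-1}\Bigl(\lambda x+\frac jq+\alpha+u\Bigr)^{-w}.
\end{equation}

Take $C_{\lambda,j,r}\ne0$ with $\lambda$ maximal, and any $\alpha\in\cA$. As $\gcd(E,\lambda)=1$, we can choose $u$ with $0\le u<\lambda$ such that the integer $e=E(j/q+\alpha+u)$ is prime to $\lambda$. The corresponding pole is $\xi=-e/(E\lambda)$.

Suppose that a term with indices $(\lambda',j',\alpha',u')$, where $\lambda'\le\lambda$, has its pole in $\xi+\Z$. Then $\lambda\mid e\lambda'$, so that $\lambda'=\lambda$. It follows that
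\[
j/q+\alpha+u\equiv j'/q+\alpha'+u'\pmod{\lambda\Z}.
\]
This forces successively $\alpha'=\alpha$, $j'=j$ and $u'=u$.

Now add up the partial-fraction coefficients of order $w+r$ at all points of $\xi+\Z$. On the right of \eqref{eq:summable} we obtain a non-zero multiple of $C_{\lambda,j,r}c_\alpha$. On the left we obtain $0$, a contradiction.
\end{proof}

Consider the $K[x]$-modules
\[
\cZ=\{F\in\cM_n:J(F)=0\}\ \subset\ \cR=\{F\in\cM_n:J(F)\in K^N\}.
\]
The following lemma is the only place where \eqref{eq:hyp} is used. Note that $T$ may be much smaller than $N$.

\begin{lemma}\label{lem:onto}
For all large $n$, the map $J\colon\cR_{<T}\to K^N$ is surjective.
\end{lemma}

\begin{proof}
Put $n'=n+M$. The space $(\cM_{n'})_{<T}$ has dimension at least
\[
qh|\Lambda_b|\,(T-Awbn')=qh\cdot Awb|\Lambda_b|\cdot(n-M).
\]
By Lemma~\ref{lem:forms}, the conditions $J_{m,i}(F)=0$ for $0\le m<qn'$ and $0\le i<h$ amount to $qh\cdot\delta\cdot(n+M)$ linear equations over $K$. By \eqref{eq:hyp}, they have a non-zero solution $F\in(\cM_{n'})_{<T}$ once $n$ is large.

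We claim that $\sigma^iF\in\cZ_{<T}$ for $0\le i\le M$. The shifted polynomial $P_{\lambda,j,r}(x+i)$ is divisible by
\[
\prod_{\alpha\in\cA}\ \prod_{v=1-\lambda i}^{\lambda(n'-i)}(y+\alpha-v)^w.
\]
The factors with $1\le v\le\lambda n$ show that it is divisible by $\Pi_{\lambda,n}(y)$. The factors with $v\le0$ show that its product with the double sum in \eqref{eq:shift} is a polynomial, of degree less than $T$. Hence $\sigma^iF\in(\cM_n)_{<T}$. This function vanishes to order $h$ at the points $m/q$ with $0\le m<q(n'-i)$, and the claim follows.

Let $\cV$ be the $K(x)$-span of $\cZ_{<T}$. Since $\dim\cE=M$, the span of $F,\sigma F,\dots,\sigma^MF$ is $\sigma$-stable. By Lemma~\ref{lem:socle} it contains $1$, and therefore $K[x]\subset\cR\cap\cV$. Hermite interpolation now shows that $J$ maps $\cR\cap\cV$ onto $K^N$. The kernel is $\cZ\cap\cV$, whose part of degree less than $T$ is $\cZ_{<T}$. Lemma~\ref{lem:reduced} applies to $\cZ\cap\cV\subset\cR\cap\cV$ and gives
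\[
\dim_K(\cR\cap\cV)_{<T}\ge\dim_K\cZ_{<T}+N.
\]
So the image of $(\cR\cap\cV)_{<T}$ under $J$ has dimension $N$.
\end{proof}

\section{Arithmetic properties}

Let $\Omega_0$ be a positive integer that clears the denominators of the $c_\alpha$ and of the coordinates, in the basis $\theta_1,\dots,\theta_\delta$, of the generators of $W$. Put
\[
\Omega_n=\Omega_0\,d_{bn}^{\,w}\,E^{2T}D_{T,2h}.
\]
Since $wbn\le T/2$, Lemma~\ref{lem:den} gives
\begin{equation}\label{eq:Omega}
\log\Omega_n\le\bigl(\log(2hE^2)+\tfrac32\bigr)T+o(n).
\end{equation}

\begin{lemma}\label{lem:arith}
For $F\in\mathcal B$ and $1\le e\le\delta$, the entries of $\Omega_nJ_e(F)$ are algebraic integers of $K$.
\end{lemma}

\begin{proof}
For $F=\binom xl$ this is Lemma~\ref{lem:den}. Let $F$ be of the second type in \eqref{eq:basis}, and put
\[
L=\lambda n,\qquad U(y)=\Pi_{\lambda,n}(y)\binom yl,\qquad U_{\alpha,v}(y)=\frac{U(y)}{(y+\alpha-v)^w}.
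\]
For $0\le m<qn$, the point $y_0=(\lambda m+j)/q$ lies in $[0,L+1)$. So $\nu\le L$ in \eqref{eq:local}, and the functions $U_{\alpha,v}$ with $1\le v\le\nu$ are polynomials. Multiplying \eqref{eq:local} by $U(y_0+\eta)$, we find that $J_{m,i}(F)$ equals $\binom{i+r}r\lambda^{i+r}$ times the coefficient of $\eta^{i+r}$ in
\begin{equation}\label{eq:entry}
U(y_0+\eta)\sum_{k\ge0}\binom{-w}k\Phi_{w+k}(j'/q)\,\eta^k-\sum_{\alpha\in\cA}c_\alpha\sum_{v=1}^{\nu}U_{\alpha,v}(y_0+\eta).
\end{equation}
The polynomial $U$ is a product of the kind considered in Lemma~\ref{lem:den}. By \eqref{eq:split}, each $d_{bn}^{\,w}U_{\alpha,v}$ is an integer multiple of such a product. As $i+r\le2h-2$, that lemma completes the proof.
\end{proof}

\section{Asymptotic estimates}

\begin{lemma}\label{lem:arch}
For all large $n$, every complex conjugate of each algebraic integer in Lemma~\ref{lem:arith} has absolute value at most $e^{\tau T}$.
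\end{lemma}

\begin{proof}
We keep the notation of the previous proof, and let $y$ be complex with $|y-y_0|\le1$. The three numbers $y$, $y+\alpha-1$ and $y+\alpha-v-1$ have absolute value at most $L+2$. By \eqref{eq:split} and \eqref{eq:binsize}, both $\binom{y+\alpha-1}L$ and its quotient by $y+\alpha-v$ are bounded by $2^{3L+4}$. We have $l<T-AwL$ and $2L\le AwL\le T/2$. Hence, for large $n$,
\[
|U(y)|,\ |U_{\alpha,v}(y)|\le2^{Aw(3L+4)+L+2+l}\le8^T.
\]
The same bound holds for $\binom xl$ when $|x-m/q|\le1$.

By Cauchy's inequality, the Taylor coefficients of these polynomials are at most $8^T$. There are $O(n)$ terms in \eqref{eq:entry}, so all conjugates of the entries of $J_e(F)$ are $O(n\,8^T)$. It remains to use \eqref{eq:Omega} and $\frac32+\log8<4$.
\end{proof}

\begin{lemma}\label{lem:padic}
For all large $n$ and any $F_1,\dots,F_N\in\mathcal B$,
\[
\bigl|\det\bigl(J(F_1),\dots,J(F_N)\bigr)\bigr|_p\le e^{\tau TN}\,p^{-N(N-1)/2}.
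\]
\end{lemma}

\begin{proof}
For a power series $G=\sum_{k\ge0}a_k(G)\,(qx)^k$, put $\|G\|=\sup_k|a_k(G)|_p\,p^k$. This norm is submultiplicative, and the operators $\frac1{r!}\frac{\d^r}{\d x^r}$ do not increase it.

We have $\|x\|=|pq|_p^{-1}\le E$, and hence $\|y+\beta\|\le E$ for $\beta\in E^{-1}\Z$. Also $|l!|_p\ge p^{-l/(p-1)}\ge2^{-l}$. So every polynomial factor in \eqref{eq:basis} has norm at most $(2E)^T$.

Next, $\alpha'=\alpha+j/q$ satisfies $|\alpha'|_p\ge|pq|_p^{-1}$, so that $\|\lambda x/\alpha'\|\le1$. The binomial series then gives $\|(\alpha'+\lambda x)^{-k}\|\le p^{-k}$ for $k\ge1$. By \eqref{eq:Z}, the norm $\|g_{\lambda,j}\|$ is finite. Therefore
\[
\|F\|=O\bigl((2E)^T\bigr),\qquad\text{and so}\quad |a_k(F)|_p\le e^{\tau T}p^{-k}
\]
for all $F\in\mathcal B$ and $k\ge0$, once $n$ is large.

Now $J(F)=\sum_ka_k(F)\,J\bigl((qx)^k\bigr)$, and the vectors $J\bigl((qx)^k\bigr)$ have entries in $\Z$. Expand the determinant by multilinearity. Only the terms with pairwise distinct exponents $k_1,\dots,k_N$ survive, and for these $k_1+\dots+k_N\ge N(N-1)/2$.
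\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop:main}}]
Assume \eqref{eq:hyp} and let $n$ be large. We regard $J,J_1,\dots,J_\delta$ as matrices with $N$ rows and with columns indexed by $\mathcal B$. Among the rows of $J_2,\dots,J_\delta$, choose a maximal linearly independent family. It forms a matrix $J'$ with $\rho\le(\delta-1)N$ rows, possibly with $\rho=0$.

The kernel of $J'$ is $\cR_{<T}$. On this kernel $J_1$ agrees with $J$, so it has rank $N$ there by Lemma~\ref{lem:onto}. Thus the rows of $J_1$ and $J'$ together are linearly independent. We can therefore select $N+\rho$ columns for which
\[
\Delta=\det\begin{pmatrix}\Omega_nJ_1\\ \Omega_nJ'\end{pmatrix}\ne0.
\]
By Lemmas \ref{lem:arith} and \ref{lem:arch}, $\Delta$ is an algebraic integer of $K$ whose conjugates are at most $(\delta N)!\,e^{\tau T\delta N}$ in absolute value. Hence
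\begin{equation}\label{eq:lower}
\log|\Delta|_p\ge\log|\mathrm{Norm}_{K/\Q}\Delta|_p\ge-\kappa\delta\tau TN-O(n\log n).
\end{equation}

By \eqref{eq:decomp}, every row of $J-J_1$ is a $\C_p$-linear combination of the rows of $J'$. So $\Delta$ is unchanged when $J_1$ is replaced by $J$. We make this replacement and apply Laplace expansion along the first $N$ rows. The number $\Omega_n$ and the entries of $\Omega_nJ'$ are $p$-adically integral, so Lemma~\ref{lem:padic} gives
\begin{equation}\label{eq:upper}
\log|\Delta|_p\le\tau TN-\tfrac12N(N-1)\log p.
\end{equation}
Compare \eqref{eq:lower} with \eqref{eq:upper}, divide by $nN$ and let $n\to\infty$. We obtain
\[
\tfrac12qh\log p\le(\kappa\delta+1)\,\tau\cdot2Awb\le4\kappa\delta\tau Awb,
\]
which is the second alternative in the proposition.
\end{proof}

Each dimension in our theorems is at least $1$, so bounded ranges of the parameters can be absorbed into the constant $c$. Inclusion--exclusion gives
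\begin{equation}\label{eq:sieve}
|\Lambda_b|\ge\frac{\varphi(E)}E\,b-2^{\pi_E},
\end{equation}
where $\pi_E$ is the number of prime factors of $E$.

\begin{proof}[Proof of Theorem \textup{\ref{thm:L}}]
Take $q=1$, $w=2$ and $h=\lfloor s/2\rfloor$. For the $L$-values, let $E=Q$ be as in \eqref{eq:L}. Let $\cA$ consist of the fractions $a/Q\in(0,1)$ with $p\nmid a$ and $\chi(a)\ne0$, and put $c_{a/Q}=\chi(a)$. Then $\Phi_k(0)=Q^kL_p(k,\chi\omega^{1-k})$.

For the Hurwitz values, \eqref{eq:Zprop} allows us to assume that $0<x<1$. We take $\cA=\{x\}$, $c_x=1$ and $E$ the denominator of $x$.

In both cases $W$ is contained in the space under consideration, and $\tau=O(\log s)$. By Proposition~\ref{prop:main} and \eqref{eq:sieve},
\[
\delta\gg\min\Bigl\{b^2,\ \frac s{b\log s}\Bigr\}
\]
for large $b$. Now choose $b=\lceil(s/\log s)^{1/3}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:hybrid}}]
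Take $K=\Q$, $E=Q$, $q=Q/p$, $\cA=\{1/Q\}$, $c_{1/Q}=1$ and $h=\lfloor(s-w)/2\rfloor+1$. Then $\Phi_k(j/q)=Z\bigl(k,(1+pj)/Q\bigr)$ and $w+2h-2\le s$, so $W$ is contained in the space under consideration. Moreover $qh\ge X/(2p)$ and $\tau=O(\log X)$.

Put $\varrho=\varphi(Q)/Q$, $Y=X/\log X$ and $b=\lceil(Y/\varrho)^{1/3}\rceil$. Since $2^{\pi_Q}/\varrho=O(Q^{1/4})=O(X^{1/4})$, inequality \eqref{eq:sieve} gives $|\Lambda_b|\ge\varrho b/2$ for large $X$. Proposition~\ref{prop:main} then yields
\[
\delta\gg_{p,w}\min\{\varrho b^2,\ Y/b\}\gg\varrho^{1/3}Y^{2/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:unif}}]
Use the data from the proof of Theorem~\ref{thm:L}, with $\chi$ trivial, $K=\Q$ and $Q=q_p$. Then $p/2\le A\le p$, and $|\Lambda_b|\ge b/2$ for every $b\ge1$. Since $s\ge p$, we have $\tau\ll\log s$ with an absolute constant. Put $Y=s\log p/\log s$. Proposition~\ref{prop:main} gives, with an absolute implied constant,
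\[
\delta\gg\min\Bigl\{pb^2,\ \frac Y{pb}\Bigr\}.
\]
If $p\le s\le p^2$, then $s/2\le Y\le p^2$, and the choice $b=1$ gives $\delta\gg s/p$. If $s\ge p^2$, then $Y\ge p^2/2$, and the choice $b=\lceil(Y/p^2)^{1/3}\rceil$ gives $\delta\gg p^{-1/3}Y^{2/3}$.
\end{proof}

\section{Final remarks}

One expects that, apart from the relations forced by parity and distribution, all the values considered here are linearly independent. Our results fall short of this. They do not give a positive proportion of independent values for a fixed $L$-function, and they do not decide the irrationality of any particular number, such as $\zeta_2(9)$.

The exponent $2/3$ comes from balancing the two terms in Proposition~\ref{prop:main}. Dilations up to $b$ provide about $b$ families of functions, each with polynomial coefficients of degree about $bn$. This is enough to cancel about $b^2$ irrational coordinates of every linear form, at the price of multiplying logarithmic heights by $b$. With the dilation $\lambda=1$ alone, and degrees about $bn$, the same argument gives the exponent $1/2$.

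The proof uses few properties of the functions $g_{\lambda,j}$. They are analytic on a common $p$-adic disc, they satisfy Lemma~\ref{lem:socle}, and their Taylor coefficients at the points $m/q$ lie in $W$ and have controlled heights. A substantially larger family with these properties would improve the exponent. Products of Hurwitz zeta functions are plentiful, but their Taylor coefficients are products of zeta values and need not lie in $W$.

\end{document}
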